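\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\bf Absence of a Critical Length\\ in the\\
Three-Dimensional Disordered $\lambda\varphi^{4}$ Model}

\subsection*{Abstract}
\end{center}

We study the lattice $\lambda\varphi^{4}$ model in $d=3$, with one direction
compactified to a circle of length $L$, in a quenched Gaussian random field.
One-loop and gap-equation calculations have predicted a critical length at
which the correlations decay as a power law. We prove that the lattice model
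has no such length. For every $L$, every positive coupling, every bare squared
mass of either sign and every non-zero disorder strength, the influence of the
boundary and both two-point functions decay exponentially. The random field may
be correlated along the compact direction. The proof uses neither planarity nor
two-valued spins, on which the corresponding theorem for the random field Ising
model on the square lattice relies.

\medskip\noindent PACS numbers: 05.50.+q, 64.60.an, 75.10.Nr

\section{Introduction}

A quenched random field can destroy a phase transition. Imry and Ma \cite{IM}
argued that in the Ising model this happens for arbitrarily weak fields when
$d\leq2$. Aizenman and Wehr \cite{AW} proved this, while Bricmont and Kupiainen
\cite{BK} showed that order survives for $d\geq3$; see also Ref.~\cite{DZ}.
The absence of order in $d=2$ does not exclude a critical point or a critical
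phase, so the rate of decay of correlations is a separate question.
Chatterjee \cite{Ch} gave the first quantitative bound. Aizenman and Peled
\cite{AP} obtained a power-law upper bound for all finite-range ferromagnetic
Ising interactions. Exponential decay was proved by Ding and Xia \cite{DX} and
by Aizenman, Harel and Peled \cite{AHP}, for nearest-neighbour Ising spins on
$\Z^2$. For general two-dimensional systems with bounded observables, Dario,
Harel and Peled \cite{DHP} bounded the averaged boundary effect by an inverse
power of an iterated logarithm.

The soft-spin version of the problem is the $\lambda\vp^4$ model in a random
field. K\"ulske \cite{Ku} proved that it orders for $d\geq 3$ when the disorder
is weak and the wells are deep. A recent field-theoretic treatment is
Ref.~\cite{HSSM}. Acosta Diaz and Svaiter \cite{AS} considered the model on
$S^1\times\mathbb{R}^{d-1}$. From the one-loop mass and from a gap equation
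they concluded that, in $d=3$ and $d=4$, there is a critical length of the
circle at which a second-order transition occurs, with power-law correlations.

The purpose of this paper is to decide this question in $d=3$, without
approximations, for the lattice model. The sites are $v=(x,j)\in\Z^2\times\Z_L$
and the action is
\begin{equation}
S=\frac12\sum_{u\sim v}(\vp_u-\vp_v)^2+\sum_v\Bigl(\frac12m_0^2\vp_v^2
+\frac{\lambda}{4!}\vp_v^4-(H+\mu_v)\vp_v\Bigr),
\label{action}
\end{equation}
where the first sum is over nearest-neighbour bonds. The field $\mu$ is
centred and Gaussian. We write $\PP$ and $\E$ for its law and its average, and
assume
\begin{equation}
\E\,\mu_{(x,j)}\mu_{(x',j')}=\delta_{xx'}V(j-j'),\qquad
\sigma_0:=\frac1L\sum_{j\in\Z_L}V(j)>0 .
\label{cov}
\end{equation}
The delta-correlated disorder of Ref.~\cite{AS} is $V(j)=\sigma\delta_{j0}$.
Disorder that is constant along the circle is $V\equiv\sigma$.

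We call $\{x\}\times\Z_L$ the column $x$, and identify a subset of $\Z^2$ with
the union of its columns. Let $|x|$ be the maximum norm, $B_n=\{|x|\leq n\}$,
and $B_n(x)=x+B_n$. The graph distance is $\dist$. The thermal average in
$\Lambda$ with boundary condition $\xi$ is $\langle\cdot\rangle^\xi_\Lambda$.

\begin{theorem}
Let $L\geq1$, $\lambda>0$, $m_0^2,H\in\mathbb{R}$, and assume Eq.~(\ref{cov}).
There are constants $C,c>0$ with the following properties.

(a) For $v$ in the column $0$ and all $n\geq1$,
\[
\E\sup_{\|\xi\|_\infty,\|\xi'\|_\infty\leq e^{n/20}}
\bigl|\langle\vp_v\rangle^{\xi}_{B_n}-\langle\vp_v\rangle^{\xi'}_{B_n}\bigr|
\leq Ce^{-cn}.
\]

(b) The averages $\langle\vp_u\rangle^0_{B_n}$ and
$\langle\vp_u\vp_v\rangle^0_{B_n}$ converge in $L^1(\PP)$ as $n\to\infty$.
The limiting connected and disconnected two-point functions satisfy
\begin{align*}
0\leq\E\bigl[\langle\vp_u\vp_v\rangle-\langle\vp_u\rangle\langle\vp_v\rangle\bigr]
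&\leq Ce^{-c\,\dist(u,v)},\\
\bigl|\E[\langle\vp_u\rangle\langle\vp_v\rangle]
-\E\langle\vp_u\rangle\,\E\langle\vp_v\rangle\bigr|&\leq Ce^{-c\,\dist(u,v)} .
\end{align*}
\end{theorem}

Thus the correlation length is finite for every $L$, even when the bulk system
is ordered. To our knowledge the theorem is new already for $L=1$. In
Refs.~\cite{DX,AHP} two copies of the Ising model are compared, and a circuit
on which they disagree carries the extremal boundary conditions. This fails
here for two reasons: a circuit does not separate a film, and two real spins
can disagree without being extremal.

We replace that step by a dichotomy. At scale $r$, shift the fields of the two
copies by an amount of order $1/r$, against their boundary conditions. If this
often stops all disagreement, then the response to a distant boundary is
depleted wherever the local field is large. If it does not, we show that the
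surviving paths act as cheap walls for the disagreement in the unshifted
system. A law of large numbers across scales, Lemma~\ref{scales}, turns either
alternative into a decay estimate.

Several tools come from earlier work. The cluster swap is from
Refs.~\cite{Sh,AHP}. The free-energy estimates of Lemma~\ref{aw} and the
selection of regular scales adapt Refs.~\cite{AW,AP}, and the use of shifted
fields follows Ref.~\cite{DX}. Surgery along a lexicographically first path was
used for percolation in slabs by Duminil-Copin, Sidoravicius and Tassion
\cite{DST}. Lemma~\ref{tort} is a version of the tortuosity argument of
Aizenman and Burchard \cite{AB}, which Ding and Xia brought to the random field
problem. We prove the versions that we need.

The paper is arranged as follows. Section 2 describes the two-replica cluster
method. Section 3 contains the estimates that involve the average over the
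disorder. In Section 4 we analyse the film and prove the theorem. Section 5
gives the conclusions. Constants $C,c>0$ may change from line to line. They
depend only on $L,\lambda,m_0^2,H,V$ and on parameters shown as subscripts.

\section{The two-replica cluster method}

A domain $\Lambda$ is a finite union of columns, and $\partial\Lambda$ is the
set of its outside neighbours. Write the action as
$-\sum\vp_u\vp_v+\sum(\mathcal U(\vp_v)-\mu_v\vp_v)$, where $\mathcal U$ is a
quartic polynomial with positive leading coefficient. We restrict the spins to
$[-M,M]$, with $2\leq M\leq\infty$. This cutoff is removed in Section 4.4.
No constant will depend on $M$.

A \emph{pair} consists of two independent replicas $\vp,\vp'$ in $\Lambda$,
with boundary conditions $\xi,\xi'$ and with fields $\nu,\nu'$ in place of
$\mu$. Put $\psi=\vp-\vp'$, $\eta=\vp+\vp'$ and $\psi^\pm=\max(\pm\psi,0)$.
Give each bond $uv$ touching $\Lambda$ an independent exponential variable
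$\mathsf e_{uv}$ of mean one. The bond is \emph{open} if
$\psi_u\psi_v>\mathsf e_{uv}$. Open bonds, paths and clusters are called
\emph{positive} or \emph{negative} according to the sign of $\psi$ on them.
We write $P$ and $\langle\cdot\rangle$ for the law and the average at fixed
fields, and call $\E P$ the annealed law. The joint weight of spins and bonds is
\begin{equation}
\begin{split}
&\prod_v e^{-\mathcal U(\vp_v)-\mathcal U(\vp'_v)
+\frac12(\nu_v+\nu'_v)\eta_v+\frac12(\nu_v-\nu'_v)\psi_v}
\prod_{uv}e^{\frac12\eta_u\eta_v}\\
&\qquad\times\prod_{uv\ \rm closed}e^{-\frac12|\psi_u\psi_v|}
\prod_{uv\ \rm open}2\sinh\bigl(\tfrac12|\psi_u\psi_v|\bigr)\one_{\psi_u\psi_v>0}.
\end{split}
\label{weight}
\end{equation}
We use two properties throughout.

\emph{Swapping.} Call the open bonds together with the unordered values
$\{\vp_v,\vp'_v\}$ the background. By Eq.~(\ref{weight}), given the
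background, the clusters that do not touch $\partial\Lambda$ have independent
signs, with weights $\exp(\pm\frac12\sum(\nu_v-\nu'_v)|\psi_v|)$.

\emph{Monotonicity.} A bond is positive exactly when
$\psi_u^+\psi_v^+>\mathsf e_{uv}$, an increasing condition on
$(\vp,-\vp',-\mathsf e)$. Each replica satisfies the FKG inequality and is
stochastically increasing in its field and boundary condition \cite{FKG}.
Hence the set of positive bonds satisfies the FKG inequality, increases with
$\xi,\nu$, and decreases with $\xi',\nu'$.

For $M<\infty$, the \emph{extremal pair} $P^{\nu,\nu'}_\Lambda$ has
$\xi\equiv M$ and $\xi'\equiv-M$. We abbreviate $P^{\mu,\mu}_\Lambda$ to
$P_\Lambda$. The positive bonds of the extremal pair dominate those of any pair
with the same fields in a larger domain, even conditionally on everything
outside $\Lambda$. Let $\CC$ consist of $\partial\Lambda$ and the sites joined
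to it by positive paths. Define
\[
D_v=\langle\psi_v\one_{v\in\CC}\rangle,\qquad
\omega_v=\sum_{u\sim v}\langle\psi_u\psi_v^+\one_{u\in\CC}\rangle ,
\]
and let $D(X),\omega(X)$ be their sums over $X\subset\Lambda$. Then
\begin{equation}
P(v\in\CC)\leq D_v+\sum_{u\sim v}D_u,\qquad
P(\CC\cap X=\emptyset)\geq e^{-\omega(X)} .
\label{basic}
\end{equation}
Indeed, let $\CC'\subset\CC$ be computed without the bonds at $v$. Given the
spins and the other bonds, $v\notin\CC$ has probability
$\exp(-\sum_{u\sim v}\psi_u\psi_v^+\one_{u\in\CC'})$. The first bound follows
by separating $\psi_v\geq1$ from $\psi_v<1$. The second follows from the Jensen
and FKG inequalities.

Let $Z^\pm_\Lambda(\nu)$ be the partition functions with boundary condition
$\pm M$, and put
\[
G(\nu)=\ln Z^+_\Lambda(\nu)-\ln Z^-_\Lambda(\nu).
\]
By swapping, $\partial G/\partial\nu_v=D_v\geq0$, computed with $\nu'=\nu$.

\begin{lemma}\label{swap}
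Consider the extremal pair $P^{\nu,\nu'}_\Lambda$.

(i) $G(\nu)-G(\nu')\leq-\ln P^{\nu,\nu'}_\Lambda(\CC\cap\{v:\nu_v>\nu'_v\}=\emptyset)$.

(ii) Suppose $\nu\leq\nu'$ and $X\subset\Lambda$. Let $q$ be the probability
under $P^{\nu,\nu'}_{\Lambda\setminus X}$ that no positive path joins
$\partial\Lambda$ to $X$. Let $F\geq0$ depend on the spins in $X$. Then
$\langle F(\vp')\rangle\geq q\langle F(\vp)\rangle$ if $F$ is increasing, and
$\langle F(\vp)\rangle\geq q\langle F(\vp')\rangle$ if $F$ is decreasing.
\end{lemma}

\begin{proof}
(i) Exchange the replicas outside $\CC$, and exchange $\nu$ with $\nu'$. This
injective map multiplies the weight by
$\exp\sum_{\CC\cap\Lambda}(\nu'_v-\nu_v)\psi_v$, which is at least one on the
stated event. So $Z^+(\nu)Z^-(\nu')$ times the probability of the event is at
most $Z^+(\nu')Z^-(\nu)$.

(ii) The event $N=\{\CC\cap X=\emptyset\}$ has probability at least $q$ given
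the spins in $X$. It is determined by the background. Given a background in
$N$, swapping shows that $\vp'$ stochastically dominates $\vp$ on $X$. For
increasing $F$ this gives
$q\langle F(\vp)\rangle\leq\langle F(\vp)\one_N\rangle\leq\langle F(\vp')\rangle$.
The decreasing case is the same.
\end{proof}

\section{The average over the disorder}

We first show that spins and fields remain of order one after conditioning on
the clusters. For related bounds without disorder see Refs.~\cite{GPPS,PV}.

\begin{lemma}\label{mom}
Consider a pair with boundary values bounded by $\Xi\geq1$. Let $\mathcal N$ be
an event determined by the open bonds and the signs of $\psi$. Put
$q_v=\vp_v^4+\vp_v'^4$. Then
\begin{equation}
\langle q_v\,|\,\mathcal N\rangle\leq CY_v,\qquad
Y_v=1+\sum_{y\in\Lambda}e^{-\dist(v,y)}(\nu_y^2+\nu_y'^2)
+\Xi^4e^{-\dist(v,\partial\Lambda)}.
\label{quenched}
\end{equation}
If $\nu-\mu$ and $\nu'-\mu$ are deterministic and bounded by one, and
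$\dist(v,\partial\Lambda)\geq8\ln\Xi$, then
\begin{equation}
\E\langle(q_v+\mu_v^2)\one_{\mathcal N}\rangle\leq C\,\E P(\mathcal N).
\label{annealed}
\end{equation}
\end{lemma}

\begin{proof}
Fix the bonds, the signs and the spins away from $v$. The point
$\mathbf x=(\vp_v,\vp'_v)$ ranges over a set that is star-shaped about the
origin, with a density $\varrho$ given by Eq.~(\ref{weight}). The divergence
theorem for $\mathbf x\varrho$ gives
$2+\langle\mathbf x\cdot\nabla\ln\varrho\rangle\geq0$. Now use
$a\,\mathcal U'(a)\geq\lambda a^4/12-C$, the bound $a\coth a\leq1+a$ for $a>0$,
and Young's inequality. For every $\delta>0$ we obtain
\[
\langle q_v|\mathcal N\rangle\leq\delta\sum_{u\sim v}\langle q_u|\mathcal N\rangle
+\nu_v^2+\nu_v'^2+C_\delta .
\]
Take $\delta$ small and consider a site $y\in\Lambda\cup\partial\Lambda$ that
maximizes $e^{-\dist(v,y)}\langle q_y|\mathcal N\rangle$. If $y\in\Lambda$,
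apply the last inequality at $y$ and absorb the sum. Otherwise use
$q_y\leq2\Xi^4$. This proves Eq.~(\ref{quenched}).

Let $p=P(\mathcal N)$, and let $\widehat\E$ be the disorder average weighted by
$p/\E p$. Since $\partial\ln p/\partial\mu_u=\langle\eta_u|\mathcal N\rangle
-\langle\eta_u\rangle$, this derivative is at most $CY_v^{1/4}$ in modulus for
$u$ in the column of $v$. Gaussian integration by parts gives
$\widehat\E\mu_v^2\leq C+C\,\widehat\E[|\mu_v|Y_v^{1/4}]$. Hence
$\widehat\E\mu_v^2\leq\delta\,\widehat\E Y_v+C_\delta$. Insert this in the
definition of $Y$, and take the maximum of $e^{-\dist(v,y)/2}\widehat\E Y_y$
over $y\in\Lambda$. For small $\delta$ the result is
$\widehat\E Y_v\leq C(1+\Xi^4e^{-\dist(v,\partial\Lambda)/2})\leq C$.
\end{proof}

Until Section 4.4, $M$ is finite. A \emph{scale} is a power of $100$ that is at
least $100\ln M$. We take $M$ large after all other parameters have been fixed,
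so every scale exceeds any given constant. Define
\[
\pi(r)=\E P_{B_r}(\CC\text{ meets the column }0),\qquad f(r)=r\pi(r).
\]
The function $\pi$ is non-increasing. Let $\ell$ be a scale. By monotonicity
and Eq.~(\ref{annealed}), under $P_\Lambda$,
\begin{equation}
\E[D(x)+\omega(x)]\leq C\pi(\ell)\qquad\text{if }B_{\ell+1}(x)\subset\Lambda .
\label{upper}
\end{equation}

\begin{lemma}\label{aw}
Let $\ell$ be a scale.

(i) For $\Lambda=B_{7\ell}$ there is a random variable $\tau$, depending only
on $\mu$ outside $B_{3\ell}$, such that $\E\tau\leq Cf(\ell)$ and
$|G(\nu)-G(\nu')|\leq\tau$ whenever $\nu=\nu'=\mu$ outside $B_{3\ell}$.

(ii) For $\Lambda=B_{7\ell}$ or $B_{40\ell}$, we have
$\E D(B_\ell)\geq c\,\ell f(100\ell)$ under $P_\Lambda$.

(iii) Let $h=t/\ell>0$, and let $(\nu,\nu')$ be $(\mu-h,\mu)$ or $(\mu,\mu+h)$.
If $B_{8\ell}(x)\subset\Lambda$, then
$\E P^{\nu,\nu'}_\Lambda(\CC\text{ meets the column }x)\leq C\pi(\ell)/t$.
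\end{lemma}

\begin{proof}
(i) Let $\tau=\omega(\{|x|=5\ell\})$, computed under
$P_{B_{7\ell}\setminus B_{3\ell}}$. Apply Lemma~\ref{swap}(i), monotonicity,
and Eqs.~(\ref{basic}) and (\ref{upper}).

(ii) Each column of $B_\ell$ meets $\CC$ with annealed probability at least
$\pi(100\ell)$. Apply Eq.~(\ref{basic}).

(iii) Consider the first case, in $B_{7\ell}$. For $0\leq a\leq h$, the field
$\mu-a\one_{B_{2\ell}}$ lies between $\nu$ and $\nu'$. So $D(B_{2\ell})$ for
our pair is at most $-\frac{d}{da}G(\mu-a\one_{B_{2\ell}})$. Integration gives
$D(B_{2\ell})\leq\tau/h$. By Eq.~(\ref{basic}), some column of $B_\ell$ meets
$\CC$ with annealed probability at most $C\pi(\ell)/t$. Monotonicity in the
domain and translation invariance give the claim. The second case is the same.
\end{proof}

The next lemma says that a typical point of $\CC$ sees typical disorder at most
scales. Fix a scale $\ell$ and a number $n$. An \emph{observable of scale $r$}
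is a function
\[
b(x)=\sum_a\beta(x,a)\,a(\mu),\qquad x\in B_{2\ell},
\]
with the following properties.
\begin{itemize}
\item The sum runs over a family of at most $n\ell^2/r^2$ functions $a$, with
$|a|\leq n$ and $|a(\mu)-a(\tilde\mu)|\leq nr\|\mu-\tilde\mu\|_\infty$.
\item The coefficients are deterministic, and $\sum_a|\beta(x,a)|\leq n$.
\item If $\beta(x,a)\neq0$, then $a$ depends only on the field in $B_{200r}(x)$.
\end{itemize}

\begin{lemma}\label{scales}
Let $r_1<\dots<r_K\leq\ell/10^4$ be scales, and let $b_k$ be an observable of
scale $r_k$. Put $\bar b=K^{-1}\sum_k(b_k-\E b_k)$. Then, under $P_{B_{7\ell}}$,
\[
\sum_{x\in B_{2\ell}}\E\bigl[(D(x)+\omega(x))\,|\bar b(x)|\bigr]
\leq C_nK^{-1/4}\,\ell f(\ell).
\]
\end{lemma}

\begin{proof}
We may subtract its mean from each $a$, and discard those that vanish. Let
$\zeta_x$ be the average of $\mu$ over the column $x$. These variables are
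independent, have variance $\sigma_0$, and are independent of $\mu-\zeta$.
Write $\partial_x=\partial/\partial\zeta_x$. Then $\partial_xG=D(x)$, and
$\sum_x|\partial_xa|\leq nr_k$ almost surely for $a$ in the $k$-th family.

Put $F_x=\bar b(x)^2$ on $B_{2\ell}$ and $F_x=0$ elsewhere, and let
$\Delta=\sum_x(\zeta_xF_x/\sigma_0-\partial_xF_x)$. Gaussian integration by
parts gives $\E\Delta=0$ and the standard identities (see Ref.~\cite{Nu},
Section 1.3)
\begin{equation}
\sum_x\E[D(x)F_x]=\E[G\Delta],\qquad
\E\Delta^2=\frac1{\sigma_0}\sum_x\E F_x^2
+\sum_{x,y}\E[\partial_yF_x\,\partial_xF_y].
\label{div}
\end{equation}
The variable $\Delta$ depends only on the field in $B_{3\ell}$. Condition on
the field outside. Lemma~\ref{aw}(i) gives $|\E[G\Delta]|\leq\E\tau\,\E|\Delta|$.

To estimate $\E\Delta^2$, let $k\leq l$. For $a$ in the $l$-th family, the sum
$\sum_x\beta(x,a)b_k(x)$ has at most $Cr_l^2$ terms. They are centred, and
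independent at distances greater than $400r_k$. Its $L^2$ norm is therefore at
most $C_nr_lr_k$. Summing over $a$,
\[
\Bigl|\sum_x\E[b_k(x)b_l(x)]\Bigr|\leq C_n\ell^2r_k/r_l .
\]
With $a$ again running over the $l$-th family, we also have
\[
\sum_{x,y}|\partial_yb_k(x)|\,|\partial_xb_l(y)|
\leq n\sum_x\Bigl(\sum_y|\partial_yb_k(x)|\Bigr)\sum_a|\partial_xa|
\leq C_n\ell^2r_k/r_l .
\]
Now $|\bar b|\leq C_n$ and $\sum_{k\leq l}r_k/r_l\leq2K$. So both terms of
$\E\Delta^2$ are at most $C_n\ell^2/K$, and
\[
\sum_x\E[D(x)\bar b(x)^2]\leq C_nK^{-1/2}\ell f(\ell).
\]
The same proof applies with $D(x)$ replaced by $D(x+e)$, for a unit vector $e$.
By Eq.~(\ref{annealed}),
$\E\langle\psi_u(1+\psi_v^2)\one_{u\in\CC}\rangle\leq C\pi(\ell)$ for
$u,v\in B_{3\ell}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Finite-size effects: non-perturbative results}

The main task is to show that $f$ is bounded. For a scale $r$, let
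$A=\{r<|x|<50r\}$. For $t\geq2$ and $h=t/r$, let $\mathcal B(r,t)$ be the set
of fields $\mu$ on $A$ such that
\[
P_A^{\mu-h,\mu+h}(\text{no positive path joins the two components of }\partial A)
\geq\tfrac12 .
\]
We call the scale $r$ \emph{$t$-blocking} if $\PP(\mathcal B(r,t))\geq\frac12$.

\subsection{Blocking scales}

\begin{lemma}\label{block}
For every $t\geq2$ there is an integer $K'$ with the following property. If
$\ell$ is a scale and $r_1<\dots<r_{K'}\leq\ell/10^4$ are $t$-blocking, then
\[
f(100\ell)\leq\tfrac18f(\ell)+C\ell/r_1 .
\]
\end{lemma}

\begin{proof}
Work in $\Lambda=B_{7\ell}$. Fix $r=r_k$ and put $h'=(t+1)/r$. Let $\zeta_A$
and $\zeta_B$ be the sums of $\zeta_x/r$ over $A$ and $B_r$. Their variances
are bounded. Choose a fixed compactly supported Lipschitz function
$0\leq\chi\leq1$, equal to one on so long an interval that
\[
g(\mu)=\bigl(1-r\,d_\infty(\mu,\mathcal B(r,t))\bigr)^+\chi(\zeta_A)\chi(\zeta_B)
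\]
has mean at least $1/4$. Here $d_\infty$ is the distance in the maximum norm on
$A$.

If $g>0$, monotonicity gives $\mu\in\mathcal B(r,t+1)$. For every $T\geq1$,
Lemma~\ref{swap}(i) then yields
\[
G\bigl(\mu-h'\one_A+(T/r)\one_{B_r}\bigr)\leq G(\mu+h'\one_A)+\ln2 .
\]
Subtract $G(\mu-h'\one_A)$ from both sides. Displaying the common field of the
two replicas as an argument of $D$, we get
\[
\int_0^{T/r}D(B_r;\mu-h'\one_A+a\one_{B_r})\,da\leq
\int_{-h'}^{h'}D(A;\mu+a\one_A)\,da+\ln2 .
\]
Multiply by $rg/\E g$, average, and undo the shifts by a Gaussian change of
variables. The densities that appear are exponentials of affine functions of
$\zeta_A,\zeta_B$, with coefficients bounded in terms of $t$ and $T$. Thus
\begin{equation}
T\,\E[D(B_r)g_1]\leq2(t+1)\,\E[D(A)g_2]+r\ln2 ,
\label{deplete}
\end{equation}
where $g_1,g_2\geq0$ have mean one and depend on the field in $B_{50r}$.
Because of the factors $\chi$, they are bounded by $C_{t,T}$ and are Lipschitz
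in the maximum norm with constant $C_{t,T}\,r$.

Sum the translates of Eq.~(\ref{deplete}) by the points of $r\Z^2\cap B_\ell$,
keeping $\Lambda$ fixed. The translates of $B_r$ cover $B_\ell$. Those of $A$
lie in $B_{2\ell}$ and have bounded overlap. On each side, the coefficient of
$D(x)$ is an observable of scale $r$. Average over $k$, and use
Lemma~\ref{scales} and Eq.~(\ref{upper}). This gives
\[
T\,\E D(B_\ell)\leq\bigl(Ct+C_{t,T}K'^{-1/4}\bigr)\ell f(\ell)+C\ell^2/r_1 .
\]
Apply Lemma~\ref{aw}(ii), and choose first $T$ and then $K'$ large.
\end{proof}

\subsection{Non-blocking scales}

A nearest-neighbour path in $\Z^2$ is \emph{free} if none of its columns meets
$\CC$. A positive path of the shifted pair occupies only part of each column
that it visits. The next lemma nevertheless produces free paths from it.

\begin{lemma}\label{glue}
Suppose that $r$ is not $t$-blocking. Let $\ep$ be a negative power of $100$,
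and let $s=\ep r$. There are a square $Q\subset B_{27r}$ of side $s$, a vector
$z$ with $r\leq|z|\leq54r$, and a set $\mathcal A$ of fields on $A$ with
$\PP(\mathcal A)\geq c\ep^4$, such that
\[
P^{\nu,\nu}_\Lambda(\text{a free path in $A$ joins $Q$ to $Q+z$})
\geq\exp\bigl[-C_\ep(1+f(r)/t)\bigr]
\]
whenever $\Lambda\supset A$ and $d_\infty(\nu,\mathcal A)<1/r$. The constants
do not depend on $t$.
\end{lemma}

\begin{proof}
In Steps 1--3 we use the pair $P=P_A^{\mu-h,\mu+h}$. With annealed probability
at least $1/4$, a positive path crosses $A$. Let $U=\{20r\leq|x|\leq30r\}$, and
call $\{24r\leq|x|\leq26r\}$ the core.

\emph{Step 1: a canonical path.} Let $\CC_0$ consist of $\partial A$ and the
sites joined to it by positive paths that avoid $U$. It has an outer and an
inner part. Let $\Sigma_1$ and $\Sigma_2$ be the sets of sites of $U$ adjacent
to these two parts. Call the bonds $uv$ with $u\in\CC_0$, $v\in U$ entry bonds,
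and let $W_0$ be the sum of $\psi_u\psi_v^+$ over them. Put $w=C_1(1+f(r)/t)$.
By Lemma~\ref{aw}(iii), Eq.~(\ref{annealed}) and Markov's inequality, for large
$C_1$ the bounds
\begin{equation}
|\Sigma_1|\leq w,\qquad W_0\leq w,\qquad|\CC\cap U|\leq wr
\label{small}
\end{equation}
hold together with annealed probability at least $7/8$.

From now on clusters are taken in $A\setminus\CC_0$. At each site, order the
incident bonds uniformly and independently at random. For $o\in\Sigma_1$,
consider the self-avoiding open paths in $A\setminus\CC_0$ that start at $o$
and stop on first reaching $\Sigma_2$. If there are any, let $\Gamma(o)$ be the
first in the resulting lexicographic order. When a positive path crosses $A$,
$\Gamma(o)$ exists for some $o\in\Sigma_1\cap\CC$.

A cluster is \emph{long} if it is negative and has at least $r$ sites in $U$.
A \emph{contact} is a site of $\Gamma(o)$ in the core within distance $L+1$ of
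a long cluster. It is \emph{good} if $|\vp|,|\vp'|,|\mu|\leq K_*$ at all sites
within distance $L+2$ of it. The constant $K_*\geq2$ is chosen in Step 3.

\emph{Step 2: there are few good contacts.} Fix $\mu$ and an ordering of the
sites, and let $o$ be the $i$-th site of $\Sigma_1$. Let $\mathcal E_i$ be the
event that $W_0\leq w$, the cluster of $o$ is positive and has at most $wr$
sites in $U$, and $\Gamma=\Gamma(o)$ exists and has at least $N$ good contacts.
We claim that
\begin{equation}
P(\mathcal E_i)\leq2e^{3w-cN},
\label{few}
\end{equation}
where $c$ may depend on $K_*$.

Mark the sites of $U$ independently with probability $1/r$. On $\mathcal E_i$,
the cluster of $o$ has no mark with probability at least $e^{-2w}$. Each long
cluster has a mark with probability at least $1-1/e$. So, with probability at
least $1/2$ and independently of the marks on the cluster of $o$, at least
$N/4$ good contacts lie within distance $L+1$ of a marked long cluster. Let
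$\mathcal E_i'$ be the event that $\mathcal E_i$ and both of these properties
hold.

Take a configuration in $\mathcal E'_i$. Close all entry bonds. Summing over
their previous states costs a factor $e^{W_0}\leq e^w$. Then exchange the
replicas on the cluster of $o$. This makes it negative and, since $\nu<\nu'$,
increases the weight.

By a fixed rule, select at least $cN$ of the above contacts, at mutual
distances greater than $2L+4$. From each, follow a shortest lattice path to the
union of the marked long clusters, and keep the part starting at its last visit
to $\Gamma$. This gives a path $p_0,\dots,p_j$ with $p_0\in\Gamma$ and $p_j$ in
a marked long cluster. Its interior sites belong neither to $\Gamma$ nor to a
marked long cluster. For an arbitrary subset $I$ of the selected contacts,
perform the following surgery on each of the corresponding paths.
\begin{itemize}
\item Give $p_0,\dots,p_j$ arbitrary new spins with $\vp\in[-2,-1]$ and
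$\vp'\in[1,2]$.
\item Open the bonds of the path, and close all other bonds at
$p_1,\dots,p_{j-1}$.
\item Reorder the bonds at $p_0$ so that the outgoing bond of $\Gamma$ is first.
\end{itemize}
Every open bond still joins sites of equal sign, and $\CC_0$ is unchanged.

The path $\Gamma$ is still the first path from $o$. Otherwise an earlier path
would leave $\Gamma$ at a site $y$ through a bond that precedes the outgoing
bond. Then $y$ is not one of the sites $p_0$. Follow this path until it returns
to $\Gamma$ or reaches $\Sigma_2$. Since the interior sites have been cut off,
it uses only bonds that were open before. If it returns, it does so after $y$,
by self-avoidance, and we can continue along $\Gamma$. In both cases an earlier
path existed before the surgery, a contradiction.

Moreover, the sites $p_0$ used by $I$ are now exactly the sites of $\Gamma$
joined to a mark by an open path that otherwise avoids $\Gamma$. This is
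because the old cluster of $o$ had no mark. Hence the new configuration
determines where the surgeries took place. To recover the old configuration,
with its entry bonds closed, we need only the following data for each surgery:
the short path, the old states of the bonds touching it, the old ordering at
$p_0$, and the old spins on it. The discrete data take a bounded number of
values, and the spins lie in a bounded set.

By Eq.~(\ref{weight}) and goodness, each surgery multiplies the density by at
least a positive constant. For an open bond retained at $p_0$ or $p_j$, this
holds because $|\psi|$ at that site changes from at most $2K_*$ to at least
$2$. Integrating over the new spins and summing over $I$, we find
$e^{-w}(1+c)^{cN}P(\mathcal E_i')\leq1$. This proves Eq.~(\ref{few}).

\emph{Step 3: closing the contacts.} Let $o$ be the first site of
$\Sigma_1\cap\CC$ for which $\Gamma=\Gamma(o)$ exists. Let $\gamma$ be the
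projection to $\Z^2$ of the first subpath of $\Gamma$ that lies in the core and
crosses it. These objects are determined by the positive bonds and the
orderings. Call the sets $\{|x|=20r\}$ and $\{|x|=30r\}$ the rims. Let $X$ be
the set of sites joined to the rims by negative paths in $U$ that avoid the
columns of $\gamma$. Let $W$ be the sum of $\psi_u^-\psi_v^-$ over the bonds
from $X$ to these columns. The number of such bonds is at most $C$ times the
number of contacts.

In the annealed law, condition on the bonds, signs and orderings. By
Eq.~(\ref{annealed}) and Markov's inequality we can choose $K_*$ and $C_2$ so
that, except with probability $1/50$, at least half of the contacts are good
and $W$ is at most $C_2$ times the number of contacts. Next take $N=C_3w$ in
Eq.~(\ref{few}), with $C_3$ so large that
$\sum_{i\leq w}P(\mathcal E_i)\leq1/100$. Together with Eq.~(\ref{small}), this
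shows that
\[
\E P(\Gamma\text{ exists and }W\leq Cw)\geq
\tfrac14-\tfrac18-\tfrac3{100}>\tfrac1{12}.
\]
Condition on the spins, the orderings, the positive bonds, and the bonds not
touching the columns of $\gamma$. With probability $e^{-W}$, no bond from $X$
to these columns is open.

Tile $\Z^2$ by squares of side $s$. For tiles $Q,Q'$, let $\mathcal F(Q,Q')$ be
the event that some path in the core joins $Q$ to $Q'$, and no negative path in
$U$ joins its columns to the rims. The ends of $\gamma$ are at least $2r$
apart, and there are at most $C\ep^{-4}$ pairs of tiles. So, for a set of
fields of probability at least $1/24$, there are $Q$ and $z$ as in the
statement, depending for now on $\mu$, with
\begin{equation}
P(\mathcal F(Q,Q+z))\geq c\ep^4e^{-Cw}.
\label{wall}
\end{equation}

\emph{Step 4: transfer to the unshifted pair.} Let $q_1,q_2$ be the numbers $q$
of Lemma~\ref{swap}(ii) for the domain $A$, the set $U$, and the fields
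$(\mu-h,\mu-1/r)$ and $(\mu+1/r,\mu+h)$ respectively. By Eq.~(\ref{basic}),
$-\ln q_i\leq\omega(\{|x|=10r\}\cup\{|x|=40r\})$, computed in $A\setminus U$.
If $\mu$ is shifted by $\pm1/r$, Lemma~\ref{aw}(iii) and Eq.~(\ref{annealed})
bound the mean of the right side by $Cf(r)/(t-1)$. On $A$, the shifted and
unshifted laws have mutual densities bounded in $L^2$. By the Markov and
Cauchy--Schwarz inequalities, $q_1q_2\geq e^{-Cw}$ with probability at least
$99/100$. By the pigeonhole principle, we can now fix $Q$ and $z$ so that this
bound and Eq.~(\ref{wall}) both hold on a set $\mathcal A$ of probability at
least $c\ep^4$.

Let $\mu\in\mathcal A$ and $|\nu-\mu|\leq1/r$ on $A$. Let
$(\tilde\vp,\tilde\vp')$ have law $P_\Lambda^{\nu,\nu}$. The probability of
$\mathcal F(Q,Q+z)$ given the spins is a function $F(\vp,\vp')$ of the spins in
$U$. It is increasing in $\vp$ and decreasing in $\vp'$. Monotonicity and
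Lemma~\ref{swap}(ii), applied to one replica at a time, give
\[
\langle F(\tilde\vp',\tilde\vp)\rangle\geq q_1q_2\langle F(\vp,\vp')\rangle .
\]
The left side is the probability of the same event for $P^{\nu,\nu}_\Lambda$,
with positive paths in place of negative ones. Since $\CC$ can reach the core
only through the rims, this event provides the required free path.
\end{proof}

\begin{lemma}\label{nonblock}
There are an integer $K$ and a constant $C_*\geq1$ with the following property.
Let $t\geq2$, and suppose that $r_k=\ell/100^{K+2-k}$, $1\leq k\leq K$, are
scales, none of them $t$-blocking. Then
\[
f(100\ell)\leq\tfrac1{400}f(\ell)+C_*\Bigl(1+\frac1t\max_kf(r_k)\Bigr).
\]
\end{lemma}

\begin{proof}
Under $P_{B_{7\ell}}$, define
\[
\rho(x,y)=-\ln P(\text{a free path in $B_{7\ell}$ joins $x$ to $y$}).
\]
By the FKG inequality, $\rho$ satisfies the triangle inequality. By
Eq.~(\ref{basic}), $\rho(x,y)\leq\omega(\gamma)$ for every path $\gamma$ from
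$x$ to $y$. We first show that
\begin{equation}
f(100\ell)\leq C\,\E\rho(0,\ell e_1).
\label{circuit}
\end{equation}
Divide $\{|x|=20\ell\}$ into $160$ segments of length $\ell$. Let $\rho_i$ be
the translated and rotated copy of $\rho(0,\ell e_1)$ for the $i$-th segment.
Consider an extremal pair in $B_{40\ell}$ whose fields equal $\mu$ outside
$B_\ell$. By monotonicity and the FKG inequality, with probability at least
$\exp(-\sum\rho_i)$ the ends of each segment are joined by a free path within
$7\ell$ of its initial point. These paths form a closed curve around $B_\ell$,
so $\CC$ misses $B_\ell$. By Lemma~\ref{swap}(i), the oscillation of $G$ as a
function of the field in $B_\ell$ is at most $\sum\rho_i$. Hence
\[
\E D(B_\ell)=\sigma_0^{-1}\E\Bigl[G\sum_{x\in B_\ell}\zeta_x\Bigr]
\leq C\ell\,\E\rho(0,\ell e_1),
\]
and Lemma~\ref{aw}(ii) gives Eq.~(\ref{circuit}).

Return to $B_{7\ell}$. Put $\Phi(x)=\rho(0,x)$ and
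$\nabla_i\Phi(x)=\Phi(x+e_i)-\Phi(x)$, so that
\begin{equation}
|\nabla_i\Phi(x)|\leq\omega(x)+\omega(x+e_i).
\label{grad}
\end{equation}
Fix $\ep$ as in Lemma~\ref{glue}, and let $\mathcal R=[0,\ell)\times[0,\sqrt\ep\,\ell)$.
Apply that lemma with $r=r_k$, and write $w_k=C_\ep(1+f(r_k)/t)$. After a
rotation we may assume $z_1=|z|$. Let $a_Q$ be the function
$(1-r\,d_\infty(\mu,\mathcal A))^+$, normalized to have mean one. Tile the
plane with translates of $Q$, and define $a_Q$ for every tile by translation.
Write $a(y)=a_Q$ for $y\in Q$, and set
\[
I_k=\frac1{z_1}\sum_{y\in\mathcal R}a(y)\bigl[\Phi(y+z)-\Phi(y)\bigr].
\]
Define $I'_k$ in the same way from the reflected construction, whose vector is
$(z_1,-z_2)$. We estimate the average $\bar I=(2K)^{-1}\sum_k(I_k+I'_k)$ in two
ways.

Let $3Q$ be the concentric square of side $3s$. A path from $Q$ to $Q+z$
crosses each of the $s$ concentric square circuits in $3Q\setminus Q$, and each
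of their translates by $z$. For $y\in Q$, ask in addition that one such
circuit, the row of $y$ in $3Q$, and their translates by $z$ be free. Then a
free path joins $y$ to $y+z$. If $a_Q>0$, use Lemma~\ref{glue},
Eq.~(\ref{basic}) and the FKG inequality, and average over the circuit. We get
\[
\sum_{y\in Q}\rho(y,y+z)\leq s^2w_k+2s\bigl[\omega(3Q)+\omega(3Q+z)\bigr].
\]
Therefore
\[
I_k\leq\sum_{Q\cap\mathcal R\neq\emptyset}a_Q\Bigl(\frac{s^2w_k}{r_k}
+2\ep\bigl[\omega(3Q)+\omega(3Q+z)\bigr]\Bigr).
\]
The coefficient of $\omega(x)$ is an observable of scale $r_k$, with $n$
depending only on $\ep$, and its mean is at most $C\ep$. The same holds for
$I'_k$. By Lemma~\ref{scales} and Eq.~(\ref{upper}),
\begin{equation}
\E\bar I\leq(C\ep+C_\ep K^{-1/4})\,\ell f(\ell)+C\ell^2\max_k(w_k/r_k).
\label{I1}
\end{equation}

For the second estimate, expand $\Phi(y+z)-\Phi(y)$ along a horizontal segment
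followed by a vertical one:
\[
I_k=\sum_xb_{k,1}(x)\nabla_1\Phi(x)+\frac{z_2}{z_1}\sum_xb_{k,2}(x)\nabla_2\Phi(x).
\]
Here each $b_{k,i}$ is an average of translates of $a\one_{\mathcal R}$, so it
is an observable of scale $r_k$. Its mean lies in $[0,1]$, and equals
$\one_{\mathcal R}$ except on at most $C\ell r_k$ columns. By
Eqs.~(\ref{upper}) and (\ref{grad}) and Lemma~\ref{scales}, replacing all these
coefficients by $\one_{\mathcal R}$ changes $\E\bar I$ by at most
$C_\ep K^{-1/4}\ell f(\ell)$. After the replacement, the vertical terms of
$I_k$ and $I'_k$ cancel. Thus $\E\sum_{\mathcal R}\nabla_1\Phi$ also obeys the
bound (\ref{I1}).

Finally, sum $\nabla_1\Phi$ along the rows of $\mathcal R$. Each vertical side
of $\mathcal R$ has $\E\omega\leq C\sqrt\ep f(\ell)$. So
\[
\E\sum_{\mathcal R}\nabla_1\Phi\geq\sqrt\ep\,\ell
\bigl[\E\rho(0,\ell e_1)-C\sqrt\ep f(\ell)\bigr].
\]
With Eq.~(\ref{circuit}) we conclude that
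\[
f(100\ell)\leq(C\sqrt\ep+C_\ep K^{-1/4})f(\ell)+C_{\ep,K}\max_kw_k .
\]
Choose $\ep$ small and then $K$ large.
\end{proof}

\subsection{Combining the two alternatives}

\begin{lemma}\label{bounded}
For all large $M$, we have $\pi(r)\leq C/r$ whenever $r\geq(\ln M)^C$.
\end{lemma}

\begin{proof}
Write $f_n=f(100^n)$, and let $100^{n_0}$ be the smallest scale. For $i\leq n$
we have $f_i\geq100^{i-n}f_n$. Take $K,C_*$ from Lemma~\ref{nonblock}, put
$t=4C_*100^{K+2}$, and take $K'$ from Lemma~\ref{block}.

Call $j\geq n_0+K+2$ \emph{regular} if $f_i\leq100^{j-i}f_j$ for
$j-K-2\leq i\leq j$. Suppose that $j$ is regular and that no scale $100^i$ with
$j-K-2\leq i\leq j-3$ is $t$-blocking. Lemma~\ref{nonblock} with
$\ell=100^{j-1}$ gives $f_j\leq f_j/4+C_*+f_j/4$, that is, $f_j\leq2C_*$.

We claim that, for large constants $N$ and $F_0$ and all $n\geq n_0+N$,
\begin{equation}
f_n\leq\max\Bigl(F_0,\ \tfrac12\max_{n-N\leq i<n}f_i\Bigr).
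\label{rec}
\end{equation}
Suppose not. Then $f_n>F_0$, and $f_i<2f_n$ throughout this range. Let $m\geq1$
satisfy $2m+K+2\leq N$, and let $j$ maximize $100^jf_j$ over $[n-N,n-m]$. Then
\[
2\cdot100^jf_n\geq100^jf_j\geq100^{n-m}f_{n-m}\geq100^{n-2m}f_n .
\]
So $j\geq n-2m$, and $j$ is regular. Also $f_j\geq100^{-N}F_0>2C_*$ if $F_0$ is
large. Hence the interval $[n-2m-K-2,\,n-m-3]$ contains the index of a
$t$-blocking scale. Choose $N$ so that there are $K'$ disjoint intervals of
this form. Lemma~\ref{block} gives $f_n\leq f_n/4+C\,100^N$, which is false for
large $F_0$. This proves Eq.~(\ref{rec}).

By Eq.~(\ref{rec}), the maximum of $f_n$ over successive blocks of $N$ indices
is at least halved until it reaches $F_0$. On the first block it is at most
$100^{n_0+N}$. Therefore $f_n\leq F_0$ for $n\geq Cn_0$. The lemma follows
because $\pi$ is non-increasing.
\end{proof}

\subsection{Exponential decay}

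\begin{lemma}\label{tort}
Let $\alpha(\ell)=\E P_{B_{3\ell}}(\CC\cap B_\ell\neq\emptyset)$, with cutoff
$M=\ell$. Then $\alpha(\ell)\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
All probabilities here are annealed. By Lemma~\ref{bounded}, $\pi(r)\leq C/r$
for $r\geq\ell^{1/3}$. So $|\CC\cap B_{2\ell}|$ has mean at most $C\ell$. If
$\CC$ meets $B_\ell$, then $\CC\cap B_{2\ell}$ contains a self-avoiding
positive path whose projection has diameter at least $\ell$. By Markov's
inequality it suffices to show, for each fixed $J$, that with probability
tending to one every such path has more than $J\ell$ steps.

In the rest of this proof, lengths are Euclidean and are measured in the
projection. Let $\sqrt\ell\leq R\ll\ell$. An $R$-\emph{piece} is a positive
path stopped when it first reaches distance $R$ from its start. It is
\emph{straight} if it stays within $R/n$ of its chord, where $n$ is a large
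constant. Tile the plane by squares of side $R$, and call a square \emph{bad}
if a straight piece starts in it. We only consider squares within $10R$ of
$B_{2\ell}$.

Round the ends of such a piece to a grid of mesh $R/n$. This leaves at most
$Cn^4$ chords for each square. Divide the rounded chord into six equal parts.
The piece comes within $3R/n$ of each of the five division points, and leaves
the translate of $B_{R/20}$ centred there. These five boxes are separated. For
the extremal pair in one box, such a connection has probability at most
$C(R/n)\pi(R/40)\leq C/n$. Now use conditional domination and the independence
of the fields in different boxes. Any $j$ given squares at mutual distances at
least $10R$ are all bad with probability at most $[Cn^4(C/n)^5]^j\leq(C/n)^j$.

Put $m=\lfloor\ell/R\rfloor$. There are at most $C^m$ connected sets of $m$
squares meeting $B_{2\ell}$. If half the squares of such a set lie within $2R$
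of a bad square, then there are $cm$ bad squares at mutual distances at least
$10R$, which can be chosen in at most $C^m$ ways. Fix $n$ large and take a
union bound. With probability at least $1-e^{-m}$, every path in question
visits $c\ell/R$ squares, at mutual distances at least $10R$, that have no bad
square within distance $2R$.

For fixed $k_0$, this holds with probability tending to one for all the lengths
$R_k=\lceil\ell^{1-k/2k_0}\rceil$, $1\leq k\leq k_0$. Take a path with at most
$J\ell$ steps. We construct nested inscribed polygons, starting with its chord.
At stage $k$, divide the part of the path between each two consecutive old
vertices into $R_k$-pieces and one remainder, and add the division points as
vertices. In each piece that is not straight, also add a point at distance more
than $R_k/n$ from its chord. Each such point increases the length of the
polygon by at least $cR_k/n^2$.

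By induction there are $o(\ell/R_k)$ old vertices, and so $o(\ell/R_k)$
remainders. The squares found above are visited by distinct pieces or
remainders, and none of these pieces is straight. Thus every stage adds at
least $c\ell/n^2$ to the length, where $c$ does not depend on $k_0$. For
$k_0>Jn^2/c$ the polygon is longer than the path, a contradiction.
\end{proof}

\begin{proof}[Proof of the theorem]
Now let $M=\infty$. Consider a pair with fields $(\mu,\mu)$ in a domain
containing $B_n$, with deterministic boundary values bounded by $e^{n/20}$. We
claim that
\begin{equation}
\E P(\text{an open path joins $B_{n/4}$ to $\partial B_{n/2}$})\leq Ce^{-cn}.
\label{arm}
\end{equation}
For $v\in B_{n/2}$, Eq.~(\ref{quenched}) gives
$\langle|\vp_v|\rangle\leq C+C\sum_ye^{-\dist(v,y)/4}|\mu_y|$. This remains
true when a source bounded by one is added to the field. Integrate with respect
to a source $\pm1$ on a set of sites $X\subset B_{n/2}$, sum over the signs,
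and take the Gaussian average. We obtain
\begin{equation}
\E\Bigl\langle\exp\sum_{v\in X}|\vp_v|\Bigr\rangle\leq C^{|X|},
\label{expmom}
\end{equation}
and likewise for $\vp'$.

Fix $\ell$ and let $n$ be large. A path as in Eq.~(\ref{arm}) visits
$j=\lfloor cn/\ell\rfloor$ boxes $B_\ell(y)$, $y\in\ell\Z^2$, such that the
boxes $B_{3\ell+1}(y)$ are disjoint and lie in $B_{n/2}$. We select them from a
connected set of at most $Cj$ points of $\ell\Z^2$, so there are at most
$Cn^2C^j$ choices. For each selected $y$ there are two possibilities. The first
is that some spin in $B_{3\ell+1}(y)$ exceeds $\ell$ in modulus. The second is
that none does, and an open path joins $B_\ell(y)$ to $\partial B_{3\ell}(y)$.

Conditioning the spins to lie in $[-\ell,\ell]$ produces the model with
$M=\ell$. So, given everything outside the box, the second possibility has
probability at most a function of the field inside it, with mean
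$2\alpha(\ell)$. The factor two accounts for the sign of the path. The first
possibility is controlled by Eq.~(\ref{expmom}). One of the two occurs in at
least $j/2$ boxes. The probability in Eq.~(\ref{arm}) is therefore at most
\[
Cn^2C^j\bigl[(2\alpha(\ell))^{j/2}+(C\ell^2e^{-\ell})^{j/4}\bigr],
\]
with $C$ independent of $\ell$. By Lemma~\ref{tort}, a large fixed $\ell$ gives
Eq.~(\ref{arm}).

The supremum in (a) is attained by the boundary conditions $\pm e^{n/20}$. By
swapping it equals $\langle\psi_v\one_{v\leftrightarrow\partial B_n}\rangle$,
where $\leftrightarrow$ denotes connection by an open path. Part (a) follows
from Eqs.~(\ref{annealed}) and (\ref{arm}).

For (b), let $O$ be $\vp_u$ or $\vp_u\vp_v$, supported in $B_{n/4}$, and let
$\Lambda\supset B_n$. Sample $\vp$ in $\Lambda$ and $\vp'$ in $B_n$,
independently and with zero boundary conditions. Given $\vp$ outside $B_n$, they
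form a pair in $B_n$. By Lemma~\ref{mom}, its boundary values exceed $e^{n/20}$
with annealed probability at most $Cne^{-n/5}$. Otherwise its bonds of either
sign are dominated by the positive bonds of the pair with boundary values
$\pm e^{n/20}$. By swapping, only backgrounds that connect the support of $O$
to $\partial B_n$ contribute to the difference of the two averages of $O$. The
Cauchy--Schwarz inequality and Eq.~(\ref{arm}) give
\[
\E\bigl|\langle O\rangle^0_\Lambda-\langle O\rangle^0_{B_n}\bigr|\leq Ce^{-cn}.
\]
The same holds for translated boxes, and the limits exist.

Since fourth moments are bounded, $\langle\vp_u\rangle$ is within $Ce^{-cn}$,
in $L^2(\PP)$, of a function of the field in the box of radius $n$ around the
column of $u$. The fields in disjoint boxes are independent, so the
disconnected function decays exponentially. Finally, for two replicas with the
same boundary condition, swapping gives
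\[
\langle\vp_u\vp_v\rangle^0_\Lambda-\langle\vp_u\rangle^0_\Lambda
\langle\vp_v\rangle^0_\Lambda
=\tfrac12\langle\psi_u\psi_v\one_{u\leftrightarrow v}\rangle\geq0 .
\]
The bound on the connected function follows from Eqs.~(\ref{annealed}) and
(\ref{arm}).
\end{proof}

\section{Conclusions}

We have shown that the random field $\lambda\vp^4$ model on $\Z^2\times\Z_L$
has a finite correlation length for all values of its parameters, as soon as
the average of the field over a column fluctuates. It has neither a critical
length nor a phase with power-law correlations. In particular, its connected
and disconnected susceptibilities are finite for every $L$.

The prediction of Ref.~\cite{AS} rests on a negative contribution of the
disorder to the size-dependent squared mass. That contribution is proportional
to the kernel of $(-\Delta+m^2)^{-2}$ at coincident points. The kernel on
$\mathbb{R}^d$ is positive, so by the method of images the $L$-dependent part
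of this term is positive as well. With this sign the one-loop mass does not
vanish for $m_0^2>0$. The theorem also covers negative $m_0^2$, where the pure
film can order and the one-loop approximation cannot decide the question.

Our estimates hold at fixed lattice spacing, and we have not treated the
continuum limit. They give no useful bound on the growth of the correlation
length with $L$. We also make no claim about $d=4$. There the film has three
infinite directions, and Refs.~\cite{BK,Ku} suggest that an ordered phase
exists. The next steps would be to determine this growth in $d=3$, and to
decide whether varying $L$ drives a transition in $d=4$.

\end{document}
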